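\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\id}{id}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\gr}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ot}{\otimes}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Quantum Groups for Non-Integer Quivers]{Quantum Groups for Non-Integer Quivers:\\ Types $H_4$, $H_3$ and $H_2$}
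\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct locally compact quantum groups with the non-crystallographic root systems $H_4$, $H_3$ and $H_2$. They are analogues of the totally positive part of a split real Lie group and of its Borel subgroup. The quantisation parameter is forced to be the golden ratio.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

In \cite{DT1,DT2}, Duffield and Tumarkin categorified the mutations of non-integer quivers of every finite type. Their main tool is a weighted unfolding, such as that of $H_4$ to $E_8$ with weights $1$ and $\gr=2\cos\frac{\pi}{5}$. The resulting theory is tropical: it provides $c$-vectors and $g$-vectors, but no coordinate ring. For integer quivers, the basic coordinate rings come from the totally positive part of a Lie group and its double Bruhat cells \cite{Lus94,FG}. Nothing of this kind is available classically in type $H$. There is no Lie group, and in ranks $3$ and $4$ there is not even a thick building \cite{Tits}. Already in rank $2$, the exchange recurrence with real exponents fails to be periodic \cite{Lampe}.

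In this paper, we show that the missing group exists as a \emph{quantum} group. We use Faddeev's quantum dilogarithm $\Phi_b$ \cite{Fad}. It defines an operation $u\oplus v$ on suitable pairs of self-adjoint operators, which adds the exponentials $e^{2\pi bu}$, $e^{2\pi bv}$ and, at the same time, the exponentials $e^{2\pi u/b}$, $e^{2\pi v/b}$. When $b^2=\gr$, the exponents $b^{-1}$ and $b$ are proportional to the two weights of the unfolding. A single positive operator $E$, together with its power $E^\gr$, can then do the work of two vertices of $E_8$.

Let $W$ be a Coxeter group of type $H_n$, with $N$ positive roots and simple roots $\alpha_i$ ($i\in I$) spanning a space $V$. Our first main result is the following (see Theorem~\ref{thm:Main} for the precise form).

\begin{thm}\label{thm:Intro}
Let $n\in\{2,3,4\}$ and $b^2=\gr$.
\begin{enumerate}[label=(\alph*)]
\item There is a locally compact quantum group $\mathbb{B}_W$, in the sense of Kustermans and Vaes, on a twisted group von Neumann algebra of $\R^{N+n}$. This algebra is generated by self-adjoint operators $e_i$ ($i\in I$) and $h_\lambda$ ($\lambda\in V$) with $[e_i,h_\lambda]=\frac{\iu}{4\pi}(\alpha_i,\lambda)$, and
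\begin{equation}\label{eq:Borel}
\Delta(h_\lambda)=h_\lambda\ot1+1\ot h_\lambda,\qquad
\Delta(e_i)=(e_i\ot1)\oplus(h_{\alpha_i}\ot1+1\ot e_i).
\end{equation}
\item There is a unimodular locally compact quantum group $\mathbb{G}_W$ on a twisted group von Neumann algebra of $\R^{2N+n}$, with one coordinate for each root of $W$ and $n$ coordinates for the torus.
\end{enumerate}
In both cases the Haar weights are explicit.
\end{thm}

Thus $\mathbb{G}_W$ has dimension $12$, $33$ or $124$. For $E_i=e^{2\pi e_i/b}$ and $K_i=e^{2\pi h_{\alpha_i}/b}$, formula \eqref{eq:Borel} is an operator form of the familiar $\Delta(E_i)=E_i\ot1+K_i\ot E_i$. The Cartan matrix relating the $K_i$ and the $E_i$ is that of $H_n$, with the irrational entry $-\gr$. The group $W$ also plays its usual role: there are quantum double Bruhat cells indexed by $W\times W$, and they multiply as the cells of Lusztig's monoid do (Corollary~\ref{cor:Cells}).

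Our second main result (Theorem~\ref{thm:Rigidity}) says that these quantum groups are isolated. In type $H$, a coproduct of the form \eqref{eq:Borel} exists only if $b^2=\gr^{\pm1}$. In particular, there is no classical limit. In type $I_2(m)$, no choice of parameters works unless $m\in\{3,4,5,6,8,12\}$. We do not decide the cases $I_2(8)$ and $I_2(12)$.

The closest earlier results are crystallographic. The rank one theory goes back to Woronowicz and Zakrzewski \cite{WZ} and Ip \cite{Ip}. De Commer, Schrader, Shapiro and Voigt \cite{DSSV} used cluster algebras to quantise $SL^+(N,\R)$ as a locally compact quantum group, and De Commer, Janssens and Malfait \cite{DJM} treated the other classical types. We take from Fock and Goncharov \cite{FG} the idea of gluing one-letter pieces along a word, and from Berenstein \cite{Ber} the use of extremal vectors. Proving invariance one letter at a time is modelled on the compact case \cite{RY}. The new ingredient is a unitary braid move of length five.

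\medskip
Section~\ref{sec:Prelim} collects the analytic tools and the unfolding. Section~\ref{sec:Heptagon} treats operator mutation in type $H_2$. In Section~\ref{sec:Words} we attach algebras to words and construct the moves between them, and in Section~\ref{sec:Cells} we show that all sequences of moves agree. Theorem~\ref{thm:Intro} is proved in Section~\ref{sec:Haar}, and rigidity in Section~\ref{sec:Rigidity}. Appendix~\ref{sec:Example} writes the braid move as a sequence of mutations of a non-integer quiver.

\section{Preliminaries}\label{sec:Prelim}

\subsection{General setup and notation}
Let $L$ be a finite-dimensional real vector space with a skew-symmetric form $\Lambda$. A \emph{Weyl system} over $L$ assigns to each $a\in L$ a self-adjoint operator, also denoted by $a$, such that $a\mapsto e^{2\pi\iu a}$ is strongly continuous and
\[
e^{2\pi\iu a}e^{2\pi\iu a'}=e^{-\pi\iu\Lambda(a,a')}e^{2\pi\iu(a+a')}.
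\]
Informally, $[a,a']=\frac{\iu}{2\pi}\Lambda(a,a')$. We use linear combinations and the symbol $\Lambda$ for any operators that belong to a common Weyl system. We write $X^a=e^{2\pi a}$, and $\Ad U(a)=UaU^*$ for a unitary $U$.

Let $\cD$ be the space of vectors $f$ for which $a\mapsto e^{2\pi\iu a}f$ extends to an entire function. It is dense, it is invariant under every $X^a$, and it is a core for every $X^a$. On $\cD$ we have $X^aX^{a'}=e^{\pi\iu\Lambda(a,a')}X^{a+a'}$. The formal adjoint of a linear combination $Y$ of these operators is denoted by $Y^\dagger$.

Let $\cN(L)$ be the twisted group von Neumann algebra of $(L,\Lambda)$, that is, the algebra generated by the regular Weyl system on $L^2(L)$. A Lebesgue measure on $L$ determines its Plancherel trace $\tau$. For $c\in L$, the weight $\tau(X^c\,\cdot\,)$ is normal, semifinite and faithful (n.s.f.). A linear injection preserving $\Lambda$ induces a normal unital embedding, and $\cN(L\oplus L')=\cN(L)\ot\cN(L')$.

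\subsection{The quantum dilogarithm}
Let $b>0$, $Q=b+b^{-1}$ and $P=\Z_{\ge0}b+\Z_{\ge0}b^{-1}$. We use the following properties of $\Phi=\Phi_b$ (see \cite[Appendix]{FKV}).
\begin{enumerate}[label=(F\arabic*)]
\item $\Phi$ is meromorphic and $|\Phi|=1$ on $\R$. Its zeros are $-\iu(\frac Q2+P)$ and its poles are $\iu(\frac Q2+P)$. It tends to $1$ as $\operatorname{Re}z\to-\infty$, uniformly in horizontal strips.
\item $\Phi(z)\Phi(-z)=\Phi(0)^2e^{\pi\iu z^2}$, and $\Phi(z-\frac{\iu\omega}2)=(1+e^{2\pi\omega z})\Phi(z+\frac{\iu\omega}2)$ for $\omega=b^{\pm1}$.
\item If $\Lambda(q,p)=1$, then $\Phi(p)\Phi(q)=\Phi(q)\Phi(q+p)\Phi(p)$.
\item Write $\widehat f(s)=\int f(z)e^{-2\pi\iu sz}dz$. Then $\widehat{\overline\Phi}(s)=\kappa\,e^{\pi\iu s^2-\pi Qs}\,\widehat\Phi(s)$ as distributions, where $|\kappa|=1$.
\end{enumerate}
Property (F4) is obtained by comparing the formulas in \cite{FKV} for the Fourier transforms of $\Phi^{\pm1}$, using (F2).

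If $\Lambda(u,v)=1$, we define
\begin{equation}\label{eq:oplus}
u\oplus v=\Ad\Phi(v-u)\,(u)=\Ad\Phi(u-v)^{-1}(v).
\end{equation}
The two expressions agree by (F2), since $\Ad e^{\pi\iu(v-u)^2}$ sends $u$ to $v$. Property (F3) gives
\begin{equation}\label{eq:exp}
\Phi(u\oplus v)=\Phi(u)\Phi(v).
\end{equation}
If $\Lambda(u,v)=\Lambda(u,w)=\Lambda(v,w)=1$, then (F3) for $q=v-u$ and $p=w-v$ gives $(u\oplus v)\oplus w=u\oplus(v\oplus w)$. The next lemma relates $\oplus$ to ordinary sums.

\begin{lem}\label{lem:Sum}
Let $\Lambda(u,v)=1$. For $\omega=b^{\pm1}$, let $S_\omega=X^{\omega u}+X^{\omega v}$, with domain the space $\cD$ of the pair $(u,v)$.
\begin{enumerate}[label=(\alph*)]
\item If $f\in\Dom X^{\omega u}\cap\Dom X^{\omega v}$, then $f\in\Dom X^{\omega(u\oplus v)}$ and $X^{\omega(u\oplus v)}f=X^{\omega u}f+X^{\omega v}f$.
\item Suppose that $b^2$ is irrational and that $f\in\Dom(S_\omega^r)^*$ for all $r\ge1$ and both values of $\omega$. Then $f\in\Dom X^{\omega(u\oplus v)}$ and $X^{\omega(u\oplus v)}f=S_\omega^*f$.
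\end{enumerate}
\end{lem}

\begin{proof}
By the Stone--von Neumann theorem, we may assume that $v-u$ is multiplication by $z$ on a space of vector-valued functions, and that $u=\frac{\iu}{2\pi}\frac{d}{dz}$. Then $\Dom X^{su}$ is the Hardy space $\mathcal H_s$ of the strip $0<\operatorname{Im}z<s$, and $X^{su}f=f(\cdot+\iu s)$.

Put $h=f/\Phi$ and $\gamma_\epsilon(z)=e^{-\epsilon z^2}$, and let $g$ be the asserted image of $f$. It suffices to show that $\gamma_\epsilon h\in\mathcal H_\omega$ for all $\epsilon>0$, with upper boundary value $\gamma_\epsilon(z+\iu\omega)g(z)/\Phi(z)$. Indeed, $X^{\omega u}$ is closed, so we can then let $\epsilon\to0$. Note that by (F1) and (F2), the function $1/\Phi$ grows at most exponentially in horizontal strips.

(a) Here $f\in\mathcal H_\omega$ and $g(z)=(1+e^{2\pi\omega(z+\iu\omega/2)})f(z+\iu\omega)=\Phi(z)h(z+\iu\omega)$. Since $\Phi$ has no zeros in the closed upper half-plane, the claim follows.

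(b) Let $s=r\omega$. By (F2), the function $R_s(z)=\Phi(z-\iu s)/\Phi(z)$ is an exponential polynomial, and $S_\omega^r=X^{su}R_s$ on $\cD$. This operator is symmetric. Put $g_s=(S_\omega^r)^*f$. Testing against $\gamma_\epsilon(\cdot-\iu s)k$ with $k\in\cD$ gives
\[
\langle\gamma_\epsilon R_sf,\,X^{su}k\rangle=\langle\gamma_\epsilon(\cdot+\iu s)g_s,\,k\rangle.
\]
Hence $\gamma_\epsilon(z)\Phi(z-\iu s)h(z)$ lies in $\mathcal H_s$, with upper boundary value $\gamma_\epsilon(z+\iu s)g_s(z)$.

It follows that $h$ extends meromorphically to the upper half-plane. Any pole $z_0$ is a zero of $\Phi(z-\iu s)$ for all large $s\in\Z b\cup\Z b^{-1}$. Therefore
\[
-\iu z_0+\tfrac Q2\in(\Z b-\Z_{\ge0}b^{-1})\cap(\Z b^{-1}-\Z_{\ge0}b)=-P,
\]
which is impossible. So $h$ is holomorphic. Now take $s=\omega$. The function $\Phi(z-\iu\omega)$ has finitely many zeros in the closed strip, and none on its boundary. Dividing by it and multiplying by another Gaussian proves the claim.
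\end{proof}

\subsection{Locally compact quantum groups}
Following \cite[Definition 1.1]{KV}, a \emph{locally compact quantum group} is a von Neumann algebra $M$ with a coassociative normal unital $*$-homomorphism $\Delta\colon M\to M\ot M$ and two n.s.f.\ weights $\psi_L,\psi_R$. These must satisfy
\[
\psi_L((\sigma\ot\id)\Delta(a))=\sigma(1)\psi_L(a),\qquad \psi_R((\id\ot\sigma)\Delta(a))=\sigma(1)\psi_R(a)
\]
for all normal positive functionals $\sigma$ and all $a\ge0$ of finite weight. It is \emph{unimodular} if one can take $\psi_L=\psi_R$. By \cite[Section 3]{KV}, invariance then holds in a strong form: for every von Neumann algebra $M'$ and every positive $A\in M'\ot M$,
\begin{equation}\label{eq:Strong}
(\id\ot\id\ot\psi_L)(\id\ot\Delta)(A)=(\id\ot\psi_L)(A)\ot1,
\end{equation}
and similarly on the right.

\subsection{The weighted unfolding}\label{sec:Unfolding}
Until the end of Section~\ref{sec:Haar}, we let $b^2=\gr$ and take $W$ of type $H_2$, $H_3$ or $H_4$. We normalise the roots by $(\alpha_i,\alpha_j)=-2\cos\frac{\pi}{m_{ij}}$, so that $(\alpha_i,\alpha_i)=2$. Put $\nu=e^{\pi\iu\gr}$, which is transcendental by the Gelfond--Schneider theorem.

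Let $\widehat I=I\times\{b,b^{-1}\}$, and define integers $\widehat a$ by
\begin{equation}\label{eq:Unfold}
\omega\omega'(\alpha_i,\alpha_j)\in\widehat a_{(i,\omega),(j,\omega')}\,\gr+\Z.
\end{equation}
Since $\gr^{-1}=\gr-1$, the matrix $\widehat a$ is the Cartan matrix of the following graph. An edge $ij$ with $m_{ij}=3$ lifts to the two edges with $\omega=\omega'$. An edge with $m_{ij}=5$ lifts to the three edges with $(\omega,\omega')\ne(b^{-1},b^{-1})$. This is the unfolding of $H_2,H_3,H_4$ to $A_4,D_6,E_8$ used in \cite{DT1}. Replacing every letter $i$ of a reduced word by the pair $(i,b),(i,b^{-1})$ gives a reduced word of the unfolded Weyl group \cite{Lus83,Muh}.

\section{Operator mutation in type $H_2$}\label{sec:Heptagon}

We need the following analogue of (F3). The five factors on the right correspond to the positive roots of $H_2$.

\begin{prop}\label{prop:Heptagon}
If $\Lambda(q,p)=\gr$, then
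\[
\Phi(p)\Phi(q)=\Phi(q)\,\Phi(p+\gr q)\,\Phi(\gr p+\gr q)\,\Phi(\gr p+q)\,\Phi(p).
\]
\end{prop}

By the Stone--von Neumann theorem, we may work in $L^2(\R)$. As in Goncharov's proof of (F3) \cite{Gon}, we deduce the identity from an algebraic periodicity. Put $\xi_0=q/\gr$ and $\xi_1=-p/\gr$, and define
\begin{equation}\label{eq:Rec}
\xi_{k+1}=(-\xi_{k-1})\oplus(\gr\xi_k-\xi_{k-1}).
\end{equation}
This makes sense because $\Lambda(\xi_k,\xi_{k-1})=\gr^{-1}$ for all $k\geq 1$, by induction.

\begin{lem}\label{lem:Period}
We have $\xi_7=\xi_0$ and $\xi_8=\xi_1$.
\end{lem}

\begin{proof}
Put $A_k=X^{\xi_k/b}$ and $B_k=X^{b\xi_k}=A_k^\gr$, and let $\cD_k$ be the space $\cD$ of the pair $(\xi_{k-1},\xi_k)$. On $\cD_k$, the operator $B_k$ commutes with $A_k$ and $B_{k-1}$, the operators $A_{k-1}$ and $B_{k-1}$ commute, and
\begin{equation}\label{eq:Comm}
A_kA_{k-1}=\nu^{-2}A_{k-1}A_k,\qquad A_kB_{k-1}=\nu^2B_{k-1}A_k,\qquad B_kA_{k-1}=\nu^2A_{k-1}B_k.
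\end{equation}
By Lemma~\ref{lem:Sum}(a), on $\cD_k$ we also have
\begin{equation}\label{eq:Exch}
A_{k-1}A_{k+1}=1-\nu^{-1}B_k,\qquad B_{k-1}B_{k+1}=1+\nu^{-1}A_kB_k.
\end{equation}

Consider the quantum torus generated by the restrictions of $A_0,B_0,A_1,B_1$ to $\cD_1$, and their inverses. Define elements $\mathsf A_k,\mathsf B_k$ of its skew field of fractions by the recursion \eqref{eq:Exch}. For the elements $-\mathsf A_k$ and $-\mathsf B_k$, the equations \eqref{eq:Exch} are the exchange relations along the bipartite belt of a quantum cluster algebra of type $A_4$. By \cite[Corollary 5.2]{BZ}, all $\mathsf A_k$ and $\mathsf B_k$ are Laurent polynomials, so they act on $\cD_1$. Consecutive pairs satisfy the commutation relations above. The commutative recursion has period $7$ \cite{FZ}, and hence so does the quantum one \cite[Theorem 6.1]{BZ}.

We claim that $\cD_1$ lies in the domains of $A_k$ and $B_k$, and that these operators restrict to $\mathsf A_k$ and $\mathsf B_k$. Suppose that this holds for $k-1$ and $k$. Let $C$ stand for $A$ or $B$, and let $S$ be the corresponding operator $S_\omega$ on $\cD_k$ for the sum \eqref{eq:Rec}. For each $r\ge1$, the relations give a polynomial $F$ such that
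\[
\mathsf C_{k-1}^r\mathsf C_{k+1}^r=F(\mathsf A_k,\mathsf B_k)\ \text{ on }\cD_1,\qquad C_{k-1}^rS^r=F(A_k,B_k)\ \text{ on }\cD_k.
\]
For $f\in\cD_1$ and $g\in\cD_k$, the induction hypothesis now yields
\[
\langle\mathsf C_{k+1}^rf,\,C_{k-1}^rg\rangle=\langle F(\mathsf A_k,\mathsf B_k)f,\,g\rangle=\langle f,\,F(A_k,B_k)^\dagger g\rangle=\langle f,\,S^rC_{k-1}^rg\rangle.
\]
Since $C_{k-1}^r\cD_k=\cD_k$, this says that $(S^r)^*f=\mathsf C_{k+1}^rf$. Lemma~\ref{lem:Sum}(b) proves the claim for $k+1$.

In particular, $A_7$ is a self-adjoint extension of the restriction of $A_0$ to the core $\cD_1$. Hence $A_7=A_0$, and likewise $A_8=A_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Heptagon}]
Put $\eta_k=\gr\xi_k$. By \eqref{eq:oplus},
\[
\eta_{k+1}=\Ad\Phi(-\eta_k)^{-1}(\gr\eta_k-\eta_{k-1})=\Ad\Phi(\eta_k)(-\eta_{k-1}).
\]
Let $\beta_0=-q$, $\beta_1=p$ and $\beta_{k+1}=\gr\beta_k-\beta_{k-1}$. Then $\beta_1,\dots,\beta_6$ are
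\[
p,\quad \gr p+q,\quad \gr p+\gr q,\quad p+\gr q,\quad q,\quad -p.
\]
Using the first formula five times gives $(\eta_5,\eta_6)=\Ad Y(-q,p)$, where $Y=\Phi(\beta_1)^{-1}\cdots\Phi(\beta_5)^{-1}$. Using the second formula twice then gives $(\eta_7,\eta_8)=\Ad(Y\Phi(p)\Phi(q))(q,-p)$. By Lemma~\ref{lem:Period}, the unitary $Y\Phi(p)\Phi(q)$ commutes with $p$ and $q$, so it is a scalar. The translation $(p,q)\mapsto(p-t,q-t)$ is an inner automorphism, and it sends every factor strongly to $1$ as $t\to\infty$. So the scalar is $1$.
\end{proof}

\section{The algebras of words and their moves}\label{sec:Words}

\subsection{Words}
A \emph{word} $\bj$ is a finite sequence of positive letters $i\in I$ and negative letters $\bar\imath$ ($i\in I$). We write $i_k\in I$ and $\varepsilon_k=\pm1$ for the index and the sign of its $k$-th letter. The word is \emph{reduced} if its positive and negative subwords are both reduced words in $W$. A \emph{block} is a run of consecutive letters of one sign.

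Let $L_\bj$ be the direct sum of a copy $\{h_\lambda:\lambda\in V\}$ of $V$ and of a line $\R x_k$ for each position $k$. Define a linear map $\wt\colon L_\bj\to V$ by $\wt x_k=\varepsilon_k\alpha_{i_k}$ and $\wt h_\lambda=\lambda$. Define $\Lambda$ by
\begin{equation}\label{eq:Form}
\Lambda(h_\lambda,h_\mu)=0,\qquad \Lambda(x_k,a)=\tfrac12(\alpha_{i_k},\wt a)\quad\text{if }a=h_\lambda\text{ or }a=x_l\text{ with }l>k.
\end{equation}
Put $\cN_\bj=\cN(L_\bj)$. Three facts are immediate from \eqref{eq:Form}.
\begin{enumerate}[label=(W\arabic*)]
\item The form does not depend on how the positive and negative subwords are interleaved. We identify the spaces of all such interleavings.
\item A vector of weight zero in the span of the variables of a block commutes with all $h_\lambda$ and with all variables outside the block.
\item A negative block, read from right to left, has the commutation relations of a positive block.
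\end{enumerate}

For a concatenation $\bj\bj'$, define $\iota\colon L_{\bj\bj'}\to L_\bj\oplus L_{\bj'}$ by $\iota(x_k)=(x_k,0)$ for the variables of $\bj$, and $\iota(a)=(h_{\wt a},a)$ for $a\in L_{\bj'}$. This map preserves $\Lambda$, so it induces an embedding $\iota\colon\cN_{\bj\bj'}\to\cN_\bj\ot\cN_{\bj'}$. We have $(\iota\ot\id)\iota=(\id\ot\iota)\iota$.

If the letter $i$ occurs at the positions $k_1<\dots<k_r$, put $e_i=x_{k_1}\oplus\dots\oplus x_{k_r}$. If $\bar\imath$ occurs at these positions, put $f_i=x_{k_r}\oplus\dots\oplus x_{k_1}$. We write $e_i^\bq$ and $f_i^\bq$ for the same sums taken within a block $\bq$. By Lemma~\ref{lem:Sum}(a) and induction,
\begin{equation}\label{eq:Feigin}
X^{\omega e_i}=X^{\omega x_{k_1}}+\dots+X^{\omega x_{k_r}}\quad\text{on }\cD,\qquad\omega=b^{\pm1}.
\end{equation}

\subsection{Moves}
A move replaces a subword $\bq'$ of consecutive letters of a word $\bj'$ by another subword $\bq$, producing a word $\bj$. We attach to it a normal unital embedding
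\[
\theta=\Ad U\circ G\colon\cN_{\bj'}\to\cN_\bj.
\]
Here $U$ is a unitary, and $G\colon L_{\bj'}\to L_\bj$ is a linear map that fixes the $h_\lambda$ and the variables outside the subword. Below, $x'_1,x'_2,\dots$ are the variables of $\bq'$ and $x_1,x_2,\dots$ are those of $\bq$.

\begin{defn}\label{defn:Moves}
There are three kinds of \emph{moves}.
\begin{enumerate}[label=(M\arabic*)]
\item A \emph{swap} has $\bq'=(\bar\jmath,i)$ and $\bq=(i,\bar\jmath)$. The map $G$ is the identification (W1). We take $U=\Phi(x_1+x_2)^{-1}$ if $i=j$, and $U=1$ otherwise. The inverse of a swap is also called a swap.
\item A \emph{doubling} has $\bq'=(i)$ and $\bq=(i,i)$. We take $G(x'_1)=x_1$ and $U=\Phi(x_2-x_1)$, so that $\theta(x_1')=x_1\oplus x_2$.
\item A \emph{braid move} has $\bq=(i,j,i,\dots)$ and $\bq'=(j,i,j,\dots)$, both of length $m=m_{ij}$. Put $y_k=x_{k+2}-x_k$ and $u_k=\sin\frac{k\pi}m/\sin\frac\pi m$. Define a vector $x_0$ by
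\begin{equation}\label{eq:x0}
\sum_{k=1}^mu_kx_{k-1}=\sum_{k=1}^mu_{k-1}x_k,
\end{equation}
and let $G(x'_k)=x_{k-1}$. We take $U=1$ if $m=2$, $U=\Phi(y_1)$ if $m=3$, and
\begin{equation}\label{eq:U}
U=\Phi(y_1)\,\Phi(y_2)\,\Phi(y_1+y_3)\,\Phi(y_3)\,\Phi(y_2)^{-1}\Phi(y_1)^{-1}\quad\text{if }m=5.
\end{equation}
\end{enumerate}
Doublings and braid moves of negative blocks are defined by the same formulas, reading the blocks from right to left.
\end{defn}

We check that $G$ preserves $\wt$ and $\Lambda$ in (M3). Let $\delta=2\cos\frac\pi m$. For $1\le l\le m$, formula \eqref{eq:Form} gives
\begin{equation}\label{eq:Table}
\Lambda(x_l,y_k)=\begin{cases}1&\text{if }l=k\text{ or }l=k+2,\\-\delta&\text{if }l=k+1,\\0&\text{otherwise.}\end{cases}
\end{equation}
For $m=2,3,5$, the difference $x_0-x_2$ equals $0$, $y_1$ and $\gr y_1+\gr y_2+y_3$ respectively. So $\wt x_0=\wt x_2$. By \eqref{eq:Table}, for $1\le l<m$ the number $\Lambda(x_0,x_l)$ is $1$ for even $l$ and $-\delta/2$ for odd $l$, as required. Moreover, $\det G=\pm1$, so braid moves are trace-preserving isomorphisms. The same is clearly true of swaps.

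In every move, $G$ preserves weights and $U$ is built from vectors of weight zero in the subword. It follows that moves are \emph{local}. A move performed in the left or right part of a concatenation satisfies
\begin{equation}\label{eq:Local}
\iota\theta=(\theta\ot\id)\iota\qquad\text{or}\qquad\iota\theta=(\id\ot\theta)\iota,
\end{equation}
respectively. The following is the key computation of the paper.

\begin{prop}\label{prop:Braid}
A braid move of a positive block sends $e_i^{\bq'}$ to $e_i^\bq$ and $e_j^{\bq'}$ to $e_j^\bq$.
\end{prop}

\begin{proof}
The case $m=2$ is trivial. For $m=3$, formula \eqref{eq:oplus} gives $\Ad U(x_1)=x_1\oplus x_3$ and $\Ad U(x_0\oplus x_2)=x_2$.

Let $m=5$. We have to show that
\[
\Ad U(x_1\oplus x_3)=x_1\oplus x_3\oplus x_5,\qquad\Ad U(x_0\oplus x_2\oplus x_4)=x_2\oplus x_4.
\]
Write $[r,s,t]=\Phi(ry_1+sy_2+ty_3)$. By \eqref{eq:Table}, we have $\Lambda(y_1,y_2)=\Lambda(y_2,y_3)=-\gr$ and $\Lambda(y_1,y_3)=1$.

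The vector $y_2$ commutes with $y_1+y_3$, and both $y_2$ and $y_3$ commute with $x_1$. Hence
\[
\Ad U(x_1\oplus x_3)=\Ad\big(U[1,0,0]\big)(x_1)=\Ad\big([1,0,0][1,0,1]\big)(x_1)=x_1\oplus x_3\oplus x_5.
\]

For the second identity, Proposition~\ref{prop:Heptagon} gives
\[
[1,0,0][0,1,0]=[0,1,0]\,K\,[1,0,0],\qquad K=[1,\gr,0][\gr,\gr,0][\gr,1,0].
\]
Also, (F3) gives $[1,0,0][1,0,1][0,0,1][1,0,0]^{-1}=[0,0,1]$. Substituting into \eqref{eq:U}, we find
\[
[0,1,0]^{-1}\,U\,[0,1,0]=K\,[0,0,1]\,K^{-1}.
\]
Now $\Lambda(\gr y_1+y_2,y_3)=0$ and $\Lambda(y_3,\gr y_1+\gr y_2)=\gr^2-\gr=1$. So another use of (F3) yields
\[
K\,[0,0,1]\,K^{-1}=[1,\gr,0]\,[0,0,1]\,[\gr,\gr,1]\,[1,\gr,0]^{-1}.
\]
The last two factors commute, because $\Lambda(y_1+\gr y_2,\gr y_1+\gr y_2+y_3)=\gr^3-2\gr^2+1=0$. Therefore
\[
U\,[0,1,0]\,[\gr,\gr,1]^{-1}=[0,1,0]\,[1,\gr,0]\,[0,0,1]\,[1,\gr,0]^{-1}.
\]
Apply both sides to $x_2$. By \eqref{eq:oplus}, the left side gives $\Ad U(x_0\oplus x_2\oplus x_4)$. By \eqref{eq:Table}, the vectors $y_1+\gr y_2$ and $y_3$ commute with $x_2$, so the right side gives $x_2\oplus x_4$.
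\end{proof}

\section{Quantum double Bruhat cells}\label{sec:Cells}

The main theorem of this section is the following.

\begin{thm}\label{thm:Coherence}
Let $\bj'$ be a reduced word and $\bj$ be any word. Any two sequences of moves from $\bj'$ to $\bj$ induce the same map $\cN_{\bj'}\to\cN_\bj$.
\end{thm}

We first record a consequence. By Tits' solution of the word problem, every word is obtained from a reduced word by moves. Two reduced words for the same pair $(u,v)\in W\times W$ are related by swaps and braid moves. Write $*$ for the Demazure product on $W$.

\begin{cor}\label{cor:Cells}
Up to canonical isomorphism, the algebra of a reduced word for $(u,v)$ depends only on $(u,v)$. Denote it by $\cN_{u,v}$. The maps $\iota\theta$ define normal unital embeddings
\[
\cN_{u*u',\,v*v'}\to\cN_{u,v}\ot\cN_{u',v'},
\]
and this family of embeddings is coassociative.
\end{cor}

\begin{proof}
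By \eqref{eq:Local}, each of the two maps into a triple tensor product is $(\iota\ot\id)\iota$ composed with a sequence of moves from a reduced word to the triple concatenation. Theorem~\ref{thm:Coherence} applies.
\end{proof}

To prove the theorem, we find generators that are respected by all moves. Call a word \emph{sorted} if its negative letters come first. Given $\bj$, sort it by moving negative letters to the left one step at a time. Let $\Theta_\bj$ be the product of the unitaries $U$ from (M1) that occur, written from left to right in the order of the steps. Any two sorting procedures differ by commuting swaps at disjoint pairs of adjacent positions. The corresponding unitaries commute by \eqref{eq:Form}, so $\Theta_\bj$ is well defined. We call the images of $e_i$, $f_i$ and $h_\lambda$ under $\Ad\Theta_\bj$ the \emph{canonical generators} of $\cN_\bj$.

\begin{lem}\label{lem:Respect}
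Every move sends the canonical generators to the corresponding canonical generators.
\end{lem}

\begin{proof}
For swaps, this is the definition of $\Theta_\bj$. Consider a doubling or braid move of a positive block $\bq'$. By (W2), it fixes the $h_\lambda$ and the variables outside the block. It sends $e_i^{\bq'}$ to $e_i^\bq$, by definition or by Proposition~\ref{prop:Braid}. Since $\oplus$ is associative, it respects all $e_i$ and $f_i$.

It remains to show that $\theta(\Theta_{\bj'})=\Theta_\bj$. Sort the word so that each later negative letter crosses the block in one go. Let such a letter be $\bar\imath$, with variable $x$, and let $i$ occur in the block at the positions $k_1<\dots<k_r$. By \eqref{eq:exp}, this crossing contributes
\[
\Phi(x_{k_r}+x)^{-1}\cdots\Phi(x_{k_1}+x)^{-1}=\Phi(e_i^\bq+x)^{-1}.
\]
So $\Theta_\bj$ depends on the block only through the operators $e_i^\bq$, which proves the claim. For a negative block, let each earlier positive letter cross it in one go. Such a letter $i$, with variable $x$, contributes $\Phi(x+f_i^\bq)^{-1}$, and the argument is the same.
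\end{proof}

\begin{lem}\label{lem:Generate}
If $\bj$ is reduced, then the canonical generators generate $\cN_\bj$.
\end{lem}

\begin{proof}
We may assume that $\bj$ is sorted. By (W3), it suffices to show, for a positive reduced word, that a unitary $T$ commuting with all $e_i$ commutes with all $x_k$.

Let $\mathcal A$ be the set of linear combinations $Y$ of the operators $X^a$ such that
\[
\langle TYf,g\rangle=\langle Tf,Y^\dagger g\rangle\qquad\text{for all }f,g\in\cD.
\]
This is an algebra. It contains the sums \eqref{eq:Feigin}, which we denote by $E_{(i,\omega)}$. Since $\cD$ is a core, $X^a$ lies in $\mathcal A$ if and only if $T$ commutes with $a$. We prove the following.

\smallskip
\noindent\emph{Claim. The algebra generated by the $E_{(i,\omega)}$ contains monomials $X^a$ and $X^{a-tx_1}$ with $t\ne0$.}
\smallskip

The claim shows that $T$ commutes with $x_1$. Subtracting $X^{\omega x_1}$, we see that $\mathcal A$ contains the sums \eqref{eq:Feigin} for the word with its first letter deleted. The lemma then follows by induction.

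To prove the claim, let $(p_1,\dots,p_r)$ be the unfolded reduced word in the alphabet $\widehat I$. Let $X_1,\dots,X_r$ be the corresponding operators $X^{\omega x_k}$. By \eqref{eq:Unfold} and \eqref{eq:Form}, we have
\[
X_kX_l=\epsilon(p_k,p_l)\,\nu^{\widehat a_{p_k,p_l}}X_lX_k\qquad(k<l),
\]
where $\epsilon$ is a symmetric sign that is trivial on letters lying over the same element of $I$. Adjoin invertible symbols $\gamma_p$ ($p\in\widehat I$) that commute with the $X_k$ and satisfy $\gamma_p\gamma_{p'}=\epsilon(p,p')\gamma_{p'}\gamma_p$. The elements $Z_k=\gamma_{p_k}X_k$ satisfy the same relations without the signs.

The sums $\gamma_pE_p=\sum_{p_k=p}Z_k$ are thus the images of the Chevalley generators under Feigin's homomorphism for the unfolded quantum enveloping algebra. By \cite[(0.7)]{Ber}, its image contains
\[
\sum_{a_1,\dots,a_r\ge0}c_a\,\chi\big(F_{p_r}^{a_r}\cdots F_{p_1}^{a_1}\big)\,Z_1^{a_1}\cdots Z_r^{a_r}
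\]
for every homogeneous linear functional $\chi$ on the negative part $U^-$. Here the $F_p$ generate $U^-$, and the $c_a$ are non-zero constants.

Take the simple module with a regular dominant highest weight $\lambda_0$. Let $\zeta_k$ be an extremal vector of weight $\lambda_k=s_{p_k}\cdots s_{p_1}\lambda_0$, and write $\lambda_k=\lambda_{k-1}-d_k\alpha_{p_k}$, so that $d_k>0$. Let $\chi(F)$ be the coefficient of $\zeta_r$ in $F\zeta_0$. The vector $F_{p_{r-1}}^{a_{r-1}}\cdots F_{p_1}^{a_1}\zeta_0$ lies in the Demazure module $U^+\zeta_{r-1}$ \cite{Kas}, whose weights are all at least $\lambda_{r-1}$. On the other hand, $\lambda_{r-1}+\alpha_{p_r}$ is not a weight. So a non-zero term has $a_r=d_r$. By induction, the only non-zero term is $a=(d_1,\dots,d_r)$.

Now replace $\zeta_0$ by $\zeta_1$ in the definition of $\chi$. The vector $\zeta_1$ is proportional to $F_{p_1}^{d_1}\zeta_0$ and is killed by $F_{p_1}$. So the only non-zero term is $a=(0,d_2,\dots,d_r)$. Finally, a homogeneous polynomial in the $\gamma_pE_p$ is a monomial in the $\gamma_p$ times a polynomial in the $E_p$. This proves the claim.
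\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Coherence}]
The two maps are normal. They agree on the canonical generators by Lemma~\ref{lem:Respect}, and hence everywhere by Lemma~\ref{lem:Generate}.
\end{proof}

\section{The quantum groups and their Haar weights}\label{sec:Haar}

Let $w_0$ be the longest element of $W$. Let $\bw$ be either a positive reduced word for $w_0$, or a reduced word for $(w_0,w_0)$. Since $w_0*w_0=w_0$, Corollary~\ref{cor:Cells} gives a coassociative map
\[
\Delta=\iota\theta\colon\cN_\bw\to\cN_\bw\ot\cN_\bw,
\]
where $\theta$ is induced by any sequence of moves from $\bw$ to $\bw\bw$.

For any reduced word, define numbers $n_k$ from right to left by
\begin{equation}\label{eq:nk}
n_k=1-\Big(\alpha_{i_k},\sum_{l>k,\ \varepsilon_l=\varepsilon_k}n_l\alpha_{i_l}\Big).
\end{equation}
Let $\rho\in V$ satisfy $(\rho,\alpha_i)=1$ for all $i$. Then $n_k=(\rho,s_{i_{l_r}}\cdots s_{i_{l_1}}\alpha_{i_k})$, where $l_1<\dots<l_r$ are the later positions of the same sign. Put
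\[
c_R=\sum_kn_kx_k,\qquad c_L=c_R-h_{\wt c_R},\qquad\psi_R=\tau(X^{Qc_R}\,\cdot\,),\qquad\psi_L=\tau(X^{Qc_L}\,\cdot\,).
\]
For $\bw$, the first and the last coefficients $n_k$ equal $1$, because $-w_0$ permutes the simple roots. Also, $\sum n_k\alpha_{i_k}=2\rho$ when the sum is taken over the letters of one sign that occurs.

\begin{thm}\label{thm:Main}
The pair $(\cN_\bw,\Delta)$ is a locally compact quantum group, with left Haar weight $\psi_L$ and right Haar weight $\psi_R$. Up to canonical isomorphism, it does not depend on the choice of reduced word.
\begin{enumerate}[label=(\alph*)]
\item If $\bw$ is positive, then $\cN_\bw$ is generated by the $e_i$ and $h_\lambda$, and $\Delta$ is given by \eqref{eq:Borel}. This is $\mathbb B_W$.
\item If $\bw$ is a word for $(w_0,w_0)$, then $\psi_L=\psi_R$. This is $\mathbb G_W$.
\end{enumerate}
\end{thm}

The proof has three steps. We show that the weights do not depend on the word, we treat words with one letter, and we then add one letter at a time.

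\begin{lem}\label{lem:Weights}
Swaps and braid moves between the possible choices of $\bw$ preserve $\psi_L$ and $\psi_R$.
\end{lem}

\begin{proof}
These moves preserve the trace, so we only need to follow $c_L$ and $c_R$.

Swaps occur only in case (b), where $c_L=c_R$. Suppose that $i$ and $\bar\imath$ are at the positions $k$ and $k+1$. By \eqref{eq:Form} and \eqref{eq:nk},
\[
\Lambda(c_R,x_k+x_{k+1})=-n_k+n_{k+1}-\Big(\alpha_i,\sum_{l>k+1}\varepsilon_ln_l\alpha_{i_l}\Big)=0.
\]
So $U$ commutes with $c_R$.

For a braid move, use the notation of (M3). The coefficients outside the block do not change. Inside the block, they are the values of a linear form on the positive roots of a dihedral root system, listed in their natural order. The move reverses this order. Hence
\[
n_k+n_{k+2}=\delta n_{k+1},\qquad n'_k=n_{m+1-k}.
\]
By the first equation and \eqref{eq:Table}, the vector $\sum n_kx_k$ commutes with all $y_k$, and thus with $U$. We also have $G(\sum n'_kx'_k)=\sum n_kx_k$. It is enough to check this for the two basic solutions of the recurrence. It is trivial for $n_k=u_k$, and it is \eqref{eq:x0} for $n_k=u_{k-1}$.
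\end{proof}

The next lemma is known (see \cite{Ip,DSSV}). We include a proof in our normalisation.

\begin{lem}\label{lem:RankOne}
Let $j$ be a single letter, and let $\Delta^j=\iota\theta$ be given by its doubling. Then $(\cN_j,\Delta^j)$ is a locally compact quantum group with Haar weights $\psi_L$ and $\psi_R$.
\end{lem}

\begin{proof}
Let $x$ be the variable and $\alpha$ the simple root of $j$, and put $h=h_\alpha$. The $h_\lambda$ with $\lambda\perp\alpha$ split off as an abelian group with its Lebesgue measure. What remains is the algebra of bounded operators on $L^2(\R)$, with $x$ the coordinate and $h=\frac1{2\pi\iu}\frac d{dx}$.

If $j$ is negative, then $x+h$ and $h$ satisfy \eqref{eq:Borel} with the tensor factors exchanged. So we may assume that $j$ is positive. By \eqref{eq:oplus}, the anti-automorphism $x\mapsto x-h$, $h\mapsto-h$ reverses the coproduct. It also exchanges $\psi_L$ and $\psi_R$. It is therefore enough to prove that $\psi_R=\operatorname{Tr}(e^{2\pi Qx}\,\cdot\,)$ is right invariant.

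Using subscripts for the tensor factors, we have $\Delta^j(a)=T(a\ot1)T^*$ with $T=\Phi(h_1+x_2-x_1)\,e^{-2\pi\iu x_1h_2}$. Explicitly,
\[
(Tf)(x_1,x_2)=\int\widehat\Phi(s)\,e^{-\pi\iu s^2+2\pi\iu s(x_2-x_1)}f(x_1+s,\,x_2-x_1-s)\,ds.
\]
Let $\eta,\zeta\in C_c^\infty(\R)$. Let $a=|\eta\rangle\langle\eta|$, and let $\sigma$ be the vector functional of $\zeta$. Then $(\id\ot\sigma)\Delta^j(a)=KK^*$, where $K$ has the kernel
\[
K(x,r)=\int\widehat\Phi(s)\,e^{\pi\iu s^2+2\pi\iu sr}\,\eta(x+s)\,\overline{\zeta(x+s+r)}\,ds.
\]
Put $g(x,r)=e^{\pi Qx}\eta(x)\overline{\zeta(x+r)}$. By (F4),
\[
\kappa\,e^{\pi Qx}K(x,r)=\int\widehat{\overline\Phi}(s)\,e^{2\pi\iu sr}g(x+s,r)\,ds=\big(\overline\Phi(h+r)\,g(\cdot,r)\big)(x).
\]
The operator $\overline\Phi(h+r)$ is unitary for every $r$. Hence
\[
\psi_R(KK^*)=\|g\|^2=\|e^{\pi Qx}\eta\|^2\|\zeta\|^2=\psi_R(a)\,\sigma(1).
\]
Since $e^{\pi Qx}$ is closed and $C_c^\infty(\R)$ is a core for it, this extends to all $\eta\in\Dom e^{\pi Qx}$ and all $\zeta$. Every positive operator of finite weight is a sum of such operators $a$, and every normal positive functional is a sum of vector functionals. The result follows.
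\end{proof}

For a letter $j$ of $\bw$, let $\Delta_j\colon\cN_\bw\to\cN_j\ot\cN_\bw$ be the map of Corollary~\ref{cor:Cells}.

\begin{lem}\label{lem:Letter}
Equation \eqref{eq:Strong} holds with $M=\cN_\bw$ and with $\Delta_j$ in place of $\Delta$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:Weights}, we may assume that $\bw=j\bw'$. By \eqref{eq:Local}, we then have
\begin{equation}\label{eq:Inter}
(\id\ot\iota)\Delta_j=(\Delta^j\ot\id)\iota,\qquad\text{where }\iota\colon\cN_\bw\to\cN_j\ot\cN_{\bw'}.
\end{equation}
Since $n_1=1$ and $\wt c_L=0$, the first component of $\iota(c_L)$ is $x_1-h_{\wt x_1}$. Thus the weight $\widetilde\psi=\tau(X^{Q\iota(c_L)}\,\cdot\,)$ on $\cN_j\ot\cN_{\bw'}$ is the tensor product of the left Haar weight of $\cN_j$ and a weight on $\cN_{\bw'}$. By Lemma~\ref{lem:RankOne}, it satisfies \eqref{eq:Strong} for the map $\Delta^j\ot\id$.

The space $L_j\oplus L_{\bw'}$ is the direct sum of $\iota(L_\bw)$ and the isotropic subspace $\{(0,h_\lambda)\}$. Therefore $\cN_j\ot\cN_{\bw'}$ is a crossed product $\iota(\cN_\bw)\rtimes V$, and $\widetilde\psi$ is the dual weight of $\psi_L$ up to a constant. The action $\vartheta$ of $V$ on $\cN_\bw$ is by translations of the variables. So $\psi_L\circ\vartheta_\lambda=t(\lambda)\psi_L$ for a continuous positive function $t$.

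Choose a non-zero $g\in C_c(V)$ and put $z=\int g(\lambda)\,(1\ot e^{2\pi\iu h_\lambda})\,d\lambda$. Haagerup's operator-valued weight \cite{Haa} sends $z^*\iota(a)z$ to $\int|g(\lambda)|^2\iota(\vartheta_{-\lambda}(a))\,d\lambda$. Hence there is a constant $0<C<\infty$ such that
\begin{equation}\label{eq:Dual}
\widetilde\psi(z^*\iota(a)z)=C\,\psi_L(a)\qquad\text{for all }a\ge0.
\end{equation}
By slicing, this remains true in the presence of extra tensor factors.

We have $(\Delta^j\ot\id)(z)=1\ot z$. Now apply the invariance of $\widetilde\psi$ to $(1\ot z^*)(\id\ot\iota)(A)(1\ot z)$, and use \eqref{eq:Inter} and \eqref{eq:Dual}. We obtain the required equation multiplied by $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Coassociativity and independence of the word follow from Corollary~\ref{cor:Cells} and Lemma~\ref{lem:Weights}.

Write $\bw=(j_1,\dots,j_r)$, and let $\iota'\colon\cN_\bw\to\cN_{j_1}\ot\dots\ot\cN_{j_r}$ be the iterate of $\iota$. We can pass from $\bw$ to $\bw\bw$ through the words $j_1\bw$, $j_1j_2\bw$, and so on. By Theorem~\ref{thm:Coherence} and \eqref{eq:Local},
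\[
(\iota'\ot\id)\Delta=(\id\ot\dots\ot\id\ot\Delta_{j_r})\cdots(\id\ot\Delta_{j_2})\Delta_{j_1}.
\]
Applying Lemma~\ref{lem:Letter} $r$ times gives $(\id\ot\psi_L)(\iota'\ot\id)\Delta(a)=\psi_L(a)1$ for all $a\ge0$. Since $\iota'$ is a normal embedding, $\psi_L$ is left invariant.

Right invariance is proved in the same way, by adding letters on the right. In the analogue of Lemma~\ref{lem:Letter}, take $\bw=\bw'j$. The second component of $\iota(c_R)$ is the variable of $j$, which gives the right Haar weight of $\cN_j$. The complementary isotropic subspace is $\{(h_\lambda,0)\}$.

In case (a), the generators are given by Lemma~\ref{lem:Generate}. By Lemma~\ref{lem:Respect}, $\theta$ sends them to the corresponding operators of the word $\bw\bw$, and applying $\iota$ gives \eqref{eq:Borel}. In case (b), we have $\wt c_R=2\rho-2\rho=0$, so $c_L=c_R$.
\end{proof}

\section{Rigidity of the parameter}\label{sec:Rigidity}

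Now let $W$ be any finite irreducible Coxeter group of rank at least $2$, and let $\bi$ be a positive reduced word for $w_0$. Choose an arbitrary parameter $b_i>0$ for each $i\in I$. Define $\cN_\bi$ as before, and use $\Phi_{b_i}$ in the sums $\oplus$ that involve the letter $i$.

\begin{thm}\label{thm:Rigidity}
Suppose that a normal unital $*$-homomorphism $\Delta\colon\cN_\bi\to\cN_\bi\ot\cN_\bi$ satisfies \eqref{eq:Borel}. Then $m_{ij}\in\{2,3,4,5,6,8,12\}$ for all $i\ne j$. If $W$ is of type $H_2$, $H_3$ or $H_4$, then $b_i^2=\gr^{\pm1}$ for all $i$.
\end{thm}

\begin{proof}
Fix $i\ne j$ with $m=m_{ij}\ge3$, and put $\delta=2\cos\frac\pi m$. Let $\omega'=b_j^{\pm1}$. If $b_i^2$ is irrational, let $\omega=b_i^{\pm1}$. If $b_i^2$ is rational with denominator $s$, let $\omega=sb_i$, so that $\omega^2\in\Z$. Formula \eqref{eq:Feigin} also holds for this $\omega$, by the quantum binomial theorem at a primitive $s$-th root of unity.

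Let $\mathcal A_r$ be the algebra generated by the sums \eqref{eq:Feigin} for $X^{\omega e_i}$ and $X^{\omega'e_j}$ in the $r$-fold concatenation $\bi^r$. We claim that $\mathcal A_r$ is a quotient of $\mathcal A_1$. Iterating $\Delta$ gives a normal map $\cN_\bi\to\cN_\bi^{\ot r}$ that sends $e_i$ and $e_j$ to the corresponding operators of $\bi^r$, embedded by $\iota$. These operators thus act on two dense invariant subspaces: the spaces $\cD$ of the Weyl systems of $\bi$ and of $\bi^r$. If a polynomial in $X^{\omega e_i}$ and $X^{\omega'e_j}$ vanishes on the first subspace, then its formal adjoint vanishes on the second. Hence so does the polynomial itself, which proves the claim.

Consider the braiding matrix
\[
q_{11}=e^{-2\pi\iu\omega^2},\qquad q_{12}=q_{21}=e^{\pi\iu\delta\omega\omega'},\qquad q_{22}=e^{-2\pi\iu\omega'^2}.
\]
Evaluate a non-commutative polynomial in $\mathcal A_r$ for large $r$. The coefficients of the square-free monomials are the coefficients of its image under the quantum symmetriser of this braiding. It follows that the Nichols algebra of the braiding is a quotient of $\mathcal A_1$.

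The algebra $\mathcal A_1$ lies in a quantum polynomial ring in finitely many variables. So the Nichols algebra has finite Gelfand--Kirillov dimension. Moreover, $q_{11}$ is either $1$ or not a root of unity. By a lemma of Rosso (\cite{Ros}, see \cite[Lemma 2.2]{AAH}), we have $q_{11}^kq_{12}q_{21}=1$ for some integer $k\ge0$. That is,
\begin{equation}\label{eq:Rosso}
\delta\omega\omega'\in\Z_{\ge0}\,\omega^2+\Z.
\end{equation}

If $b_i^2$ is rational, then $\delta sb_ib_j^{\pm1}$ are non-zero integers. So $b_j^2$ and $\delta^2$ are rational, and $m\in\{3,4,6\}$.

Otherwise, by symmetry, both $b_i^2$ and $b_j^2$ are irrational. Using \eqref{eq:Rosso} for both values of $\omega$, we find that $\delta\omega'$ is a non-negative integer combination of $b_i$ and $b_i^{-1}$. The coefficient of $\omega$ vanishes exactly when $\delta\omega\omega'\in\Z$. The same holds with $i$ and $j$ exchanged.

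These coefficients form a non-negative integer $4\times4$ matrix $M$ with zero diagonal and a symmetric pattern of zeros. It has the positive eigenvector $(b_i,b_i^{-1},b_j,b_j^{-1})$, with eigenvalue $\delta<2$. By \cite[Theorem 4.3]{Kac}, the matrix $2-M$ is a Cartan matrix of finite type. Each of its components has Coxeter number $m$, since the Perron eigenvalue of the corresponding block of $M$ is $2\cos\frac\pi m$. The Coxeter numbers in ranks $2$, $3$ and $4$ are $3,4,5,6,8$ and $12$. This proves the first statement.

In type $H$, the diagram is connected and has an edge with $m=5$, so no $b_i^2$ is rational. For that edge, $2-M$ is of type $A_4$, with eigenvector proportional to $(1,\gr,\gr,1)$. This gives $b_i^2,b_j^2\in\{\gr,\gr^{-1}\}$. For an edge with $m=3$, the matrix is of type $A_2\times A_2$, which gives $b_j=b_i^{\pm1}$. The second statement follows.
\end{proof}

\appendix
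\section{A worked example}\label{sec:Example}

We explain where the unitary \eqref{eq:U} comes from. For the word $(1,2,1,2,1)$ of type $H_2$, consider the exchange matrix $(\Lambda(y_k,y_l))$. Its quiver is an oriented triangle with weights $\gr$, $\gr$ and $1$. Mutation at the first vertex turns it into a quiver of shape $H_3$.

Mutation at $k$ with a sign $\varepsilon$ replaces $y_k$ by $-y_k$, and replaces $y_l$ by $y_l+[\varepsilon\Lambda(y_k,y_l)]_+\,y_k$ for $l\ne k$. We attach to it the factor $\Phi(\varepsilon y_k)^\varepsilon$. Starting from $(y_1,y_2,y_3)$, we perform six mutations.
\[
\begin{array}{c|c|l|l}
k&\varepsilon&\text{factor}&\text{new triple}\\\hline
1&+&\Phi(y_1)&(-y_1,\ y_2,\ y_1+y_3)\\
2&+&\Phi(y_2)&(-y_1,\ -y_2,\ y_1+y_3)\\
3&+&\Phi(y_1+y_3)&(y_3,\ -y_2,\ -y_1-y_3)\\
1&+&\Phi(y_3)&(-y_3,\ -y_2,\ -y_1)\\
2&-&\Phi(y_2)^{-1}&(-y_3-\gr y_2,\ y_2,\ -y_1)\\
3&-&\Phi(y_1)^{-1}&(-y_3-\gr y_2-\gr y_1,\ y_2,\ y_1)
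\end{array}
\]
The product of the factors is \eqref{eq:U}. The last triple is $(x_2-x_0,\,y_2,\,y_1)$. Up to order, it is the image under $G$ of the triple of the word $(2,1,2,1,2)$. Thus the braid move of type $H_2$ is a sequence of six mutations in the mutation class of $H_3$.

\begin{thebibliography}{99}

\bibitem{AAH} N.~Andruskiewitsch, I.~Angiono and I.~Heckenberger. On finite GK-dimensional Nichols algebras of diagonal type. arXiv:1803.08804.

\bibitem{Ber} A.~Berenstein. Group-like elements in quantum groups and Feigin's conjecture. arXiv:q-alg/9605016.

\bibitem{BZ} A.~Berenstein and A.~Zelevinsky. Quantum cluster algebras. \emph{Adv. Math.}, 195:405--455, 2005.

\bibitem{DJM} K.~De Commer, G.~Janssens and W.~Malfait. Haar measure for totally positive split real semisimple quantum groups of classical type. arXiv:2610.13213.

\bibitem{DSSV} K.~De Commer, G.~Schrader, A.~Shapiro and C.~Voigt. Quantum $SL^+(N,\R)$ as a locally compact quantum group. arXiv:2512.21579.

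\bibitem{DT1} D.~D. Duffield and P.~Tumarkin. Categorifications of non-integer quivers: Types $H_4$, $H_3$ and $I_2(2n+1)$. \emph{Represent. Theory}, 28:275--327, 2024.

\bibitem{DT2} D.~D. Duffield and P.~Tumarkin. Categorifications of non-integer quivers: Type $I_2(2n)$. arXiv preprint, 2023.

\bibitem{Fad} L.~D. Faddeev. Discrete Heisenberg--Weyl group and modular group. \emph{Lett. Math. Phys.}, 34:249--254, 1995.

\bibitem{FKV} L.~D. Faddeev, R.~M. Kashaev and A.~Yu. Volkov. Strongly coupled quantum discrete Liouville theory. I: Algebraic approach and duality. \emph{Comm. Math. Phys.}, 219:199--219, 2001.

\bibitem{FG} V.~V. Fock and A.~B. Goncharov. Cluster $\mathcal X$-varieties, amalgamation, and Poisson--Lie groups. In \emph{Algebraic geometry and number theory}, Progr. Math. 253, pages 27--68. Birkh\"auser, 2006.

\bibitem{FZ} S.~Fomin and A.~Zelevinsky. $Y$-systems and generalized associahedra. \emph{Ann. of Math.}, 158:977--1018, 2003; and Cluster algebras IV: Coefficients. \emph{Compos. Math.}, 143:112--164, 2007.

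\bibitem{Gon} A.~B. Goncharov. Pentagon relation for the quantum dilogarithm and quantized $\mathcal M^{\mathrm{cyc}}_{0,5}$. In \emph{Geometry and dynamics of groups and spaces}, Progr. Math. 265, pages 415--428. Birkh\"auser, 2008.

\bibitem{Haa} U.~Haagerup. On the dual weights for crossed products of von Neumann algebras II. \emph{Math. Scand.}, 43:119--140, 1978.

\bibitem{Ip} I.~C.-H. Ip. Representation of the quantum plane, its quantum double and harmonic analysis on $GL_q^+(2,\R)$. arXiv:1108.5365.

\bibitem{Kac} V.~G. Kac. \emph{Infinite dimensional Lie algebras}. Third edition, Cambridge University Press, 1990.

\bibitem{Kas} M.~Kashiwara. The crystal base and Littelmann's refined Demazure character formula. \emph{Duke Math. J.}, 71:839--858, 1993.

\bibitem{KV} J.~Kustermans and S.~Vaes. Locally compact quantum groups in the von Neumann algebraic setting. \emph{Math. Scand.}, 92:68--92, 2003.

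\bibitem{Lampe} P.~Lampe. On the approximate periodicity of sequences attached to noncrystallographic root systems. arXiv:1607.04223.

\bibitem{Lus83} G.~Lusztig. Some examples of square integrable representations of semisimple $p$-adic groups. \emph{Trans. Amer. Math. Soc.}, 277:623--653, 1983.

\bibitem{Lus94} G.~Lusztig. Total positivity in reductive groups. In \emph{Lie theory and geometry}, Progr. Math. 123, pages 531--568. Birkh\"auser, 1994.

\bibitem{Muh} B.~M\"uhlherr. Coxeter groups in Coxeter groups. In \emph{Finite geometry and combinatorics}, London Math. Soc. Lecture Note Ser. 191, pages 277--287. Cambridge University Press, 1993.

\bibitem{RY} N.~Reshetikhin and M.~Yakimov. Quantum invariant measures. \emph{Comm. Math. Phys.}, 224:399--426, 2001.

\bibitem{Ros} M.~Rosso. Quantum groups and quantum shuffles. \emph{Invent. Math.}, 133:399--416, 1998.

\bibitem{Tits} J.~Tits. Endliche Spiegelungsgruppen, die als Weylgruppen auftreten. \emph{Invent. Math.}, 43:283--295, 1977.

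\bibitem{WZ} S.~L. Woronowicz and S.~Zakrzewski. Quantum `$ax+b$' group. \emph{Rev. Math. Phys.}, 14:797--828, 2002.

\end{thebibliography}
\end{document}
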